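# Exact tail asymptotics in the four-dimensional uniform spanning tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the exact asymptotics, constants included, for the tails of the intrinsic radius, the volume and the extrinsic radius of the past of the origin in the uniform spanning tree of $\mathbb Z^4$. We do the same for the component of the origin in the $0$-wired uniform spanning forest. Hutchcroft and Sousi had determined two of these six tails up to constants and three up to a factor $(\log n)^{o(1)}$, and had bounded the sixth from above. All six follow from a scaling limit: both trees converge, as measures and as compact sets in space-time, to the canonical measure of super-Brownian motion. The main new estimate is a lower mass bound, which excludes long arms carrying little volume.

## 1 Introduction

At its upper-critical dimension, a critical model is expected to resemble critical branching random walk once distances, masses and probabilities are corrected by powers of a logarithm. For the uniform spanning tree this dimension is four, and the powers were identified by Hutchcroft and Sousi [HS]. Here we turn their estimates into asymptotic equalities and identify the scaling limit behind the constants.

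The uniform spanning tree of $\mathbb Z^4$ is the weak limit of the uniform spanning trees of large boxes. It is a single one-ended tree [Pem, BLPS], so each vertex has a unique path to infinity, called its **future**. The **past** $\mathfrak P(x)$ is the finite tree of vertices whose future passes through $x$, and we write $\mathfrak P=\mathfrak P(0)$. The radii $\mathrm{rad}_{\rm int}$ and $\mathrm{rad}_{\rm ext}$ are measured from $0$, in the graph metrics of the tree and of $\mathbb Z^4$ respectively. Theorems 1.1 and 1.2 of [HS] state that
$$\mathbb P(\mathrm{rad}_{\rm int}(\mathfrak P)\ge n)\asymp\frac{(\log n)^{1/3}}n,\qquad \mathbb P(|\mathfrak P|\ge n)\asymp\frac{(\log n)^{1/6}}{n^{1/2}},\qquad \mathbb P(\mathrm{rad}_{\rm ext}(\mathfrak P)\ge n)=\frac{(\log n)^{2/3+o(1)}}{n^2}.$$

Our results involve two constants. Let $X,X'$ be independent simple random walks from $0$, and let $\mathsf{LE}$ denote loop-erasure. Lawler, Sun and Wu [LSW] proved that
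$$\alpha=\lim_{n\to\infty}(\log n)^{1/3}\,\mathbb P\big(X'[1,n]\cap\mathsf{LE}(X)=\varnothing\big)$$
exists in $(0,\infty)$. Let $\theta\in(0,\infty)$ be the value at $0$ of the maximal nonnegative solution of $\Delta u=4u^2$ in the open unit $\ell^1$ ball of $\mathbb R^4$.

**Theorem 1.1 (The past).** *As $n\to\infty$,*
$$\mathbb P(\mathrm{rad}_{\rm int}(\mathfrak P)\ge n)\sim\frac{24\alpha^2}{\pi^2}\,\frac{(\log n)^{1/3}}{n},\qquad \mathbb P(|\mathfrak P|\ge n)\sim\frac{2^{4/3}\sqrt3\,\alpha}{\pi^{3/2}}\,\frac{(\log n)^{1/6}}{n^{1/2}},$$
$$\mathbb P(\mathrm{rad}_{\rm ext}(\mathfrak P)\ge n)\sim\frac{12\cdot2^{2/3}\alpha\theta}{\pi^2}\,\frac{(\log n)^{2/3}}{n^2}.$$

The extrinsic radius may be measured in any norm, with $\theta$ defined from its unit ball. The first asymptotic also has a local form.

**Corollary 1.2.** $\mathbb P(\mathrm{rad}_{\rm int}(\mathfrak P)=n)\sim 24\alpha^2\pi^{-2}(\log n)^{1/3}n^{-2}$.

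**Relation to previous work.** Peres and Revelle [PR] and Schweinsberg [Sch] proved that distances between typical points in the uniform spanning tree of a torus converge to those of the continuum random tree, for $d\ge5$ and $d=4$ respectively. On $\mathbb Z^4$, Halberstam and Hutchcroft [HH] found the volume growth of intrinsic balls. Markering [Mar] proved a law of large numbers for the capacity of loop-erased random walk.

The closest work is that of Liu [Liu], who proved that the whole tree, seen from the origin, converges to the spatial Brownian Kesten tree in a Gromov-weak topology. He also identified the capacity constant $\pi^2/12$ that appears below. As he points out, that topology does not control branches of small mass, and such control is what a one-arm probability requires. Our Section 5 shares with [Liu] the method of computing moments by adding one branch at a time in Wilson's algorithm.

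Deducing one-arm asymptotics from convergence of measures is a known strategy in high dimensions [vdHH, HP]. Cabezas, Croydon, Fribergh and Kawamoto [CCFK] carry it out for percolation by means of a lower mass bound. Such bounds originate in [ALW], and Archer, Nachmias and Shalev [ANS] proved one for spanning trees of high-dimensional tori by a multiscale argument.

### 1.1 The $0$-wired uniform spanning forest

Wiring the origin to infinity gives the $0$-wired uniform spanning forest of Járai and Redig [JR]. Let $\mathfrak T_0$ be the component of the origin, which is finite. Let $\beta$ be the probability that simple random walk never returns to its starting point.

**Theorem 1.3.** *As $n\to\infty$,*
$$\mathbb P(\mathrm{rad}_{\rm int}(\mathfrak T_0)\ge n)\sim\frac{24\alpha\beta}{\pi^2}\,\frac{(\log n)^{2/3}}{n},\qquad \mathbb P(|\mathfrak T_0|\ge n)\sim\frac{2\sqrt3\,\beta}{\pi^{3/2}}\,\frac{(\log n)^{1/2}}{n^{1/2}},$$
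$$\mathbb P(\mathrm{rad}_{\rm ext}(\mathfrak T_0)\ge n)\sim\frac{24\beta\theta}{\pi^2}\,\frac{\log n}{n^2}.$$

In [HS, Theorem 1.7], all three upper bounds carry a factor $(\log n)^{o(1)}$, and no matching lower bound is given for the volume.

### 1.2 The scaling limit

We index scales by a random walk time $t\ge3$, and set
$$n_t=\frac{\alpha t}{(\log t)^{1/3}},\qquad\kappa_t=\frac{\pi^2}{12}\,\frac t{\log t},\qquad V_t=t\kappa_t .$$
From now on $T$ is either $\mathfrak P$ or $\mathfrak T_0$, with tree metric $d$. Put $Z_t=V_t/n_t$ if $T=\mathfrak P$, and $Z_t=\kappa_t/\beta$ if $T=\mathfrak T_0$. Define a measure on $\mathbb R^4\times\mathbb R_+$ and its support by
$$Y_t=\frac1{V_t}\sum_{x\in T}\delta_{(x/\sqrt t,\;d(0,x)/n_t)},\qquad\mathcal R_t=\operatorname{supp}Y_t .$$

Let $\mathbb N$ be the canonical measure of super-Brownian motion from $0$, with branching mechanism $\lambda^2/2$ and spatial covariance $I/4$. Let $\mathbf Y$ be its space-time occupation measure and $\mathbf R=\operatorname{supp}\mathbf Y$. We give finite measures the weak topology and compact sets the Hausdorff metric.

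**Theorem 1.4.** *Let $\Phi(Y,\mathcal R)$ be bounded and continuous, and suppose that for some $\varepsilon>0$ it vanishes whenever $\mathcal R$ lies within distance $\varepsilon$ of the origin. Then*
$$Z_t\,\mathbb E\,\Phi(Y_t,\mathcal R_t)\longrightarrow\mathbb N[\Phi(\mathbf Y,\mathbf R)]\qquad\text{as }t\to\infty.$$

### 1.3 Corollaries for the Abelian sandpile model

Add a grain at the origin to the uniform recurrent sandpile on $\mathbb Z^4$. Let $\mathrm{AvC}$ be the set of sites that topple and $|\mathrm{Av}|$ the total number of topplings. We can remove the factors $(\log n)^{o(1)}$ from the upper bounds of [HS, Corollary 1.9].

**Corollary 1.5.** *For $n\ge2$,*
$$\mathbb P(\mathrm{rad}_{\rm ext}(\mathrm{AvC})\ge n)\lesssim\frac{\log n}{n^2},\qquad\mathbb P(|\mathrm{Av}|\ge n)\lesssim\frac{(\log n)^{1/2}}{n^{1/2}}.$$

We expect these bounds to be sharp but have not proved it. The lower bounds of [HS] remain smaller by a factor $(\log n)^{1/3}$. The law of $\mathfrak T_0$ gives the expected number of large *waves*, and one would need to show that an avalanche rarely contains many of them. (In [LLS], which treats $d=3$, this correspondence is stated for the first wave alone. We can justify it only for the sum over all waves.)

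### 1.4 About the proof and organization

Part I shows that $t$ steps of a walk produce a loop-erasure of length about $n_t$ and capacity about $\kappa_t$, uniformly over subintervals. In Wilson's algorithm, new branches attach to a set according to its equilibrium measure. In our units, a branch therefore receives further branches at rate one per unit length, as in super-Brownian motion. Section 5 uses this to prove convergence of $Y_t$.

The lower mass bound is proved in Section 6. The difficulty is that a large loop disrupts a loop-erased walk with probability of order $1/\log t$, whereas we need errors that are polynomially small in the scale. We show that the path from a vertex of $T$ passes, in most annuli around that vertex, through a ball that the underlying walk enters during only one short time interval. Cycle popping turns these balls into independent chances to collect mass. (Repeated trials in disjoint regions also underlie the volume bounds of Barlow and Járai [BJ] for $d\ge5$.) Section 7 deduces the theorems. We use neither random interlacements nor the tail estimates of [HS].

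# Part I: Loop-erased random walk

## 2 Background

The walks $X,X'$ start at $0$ unless stated otherwise. We write $X^m=X[0,m]$, and $\tau_K,\tau_K^+$ for the first hitting and first positive hitting times of $K$. The open Euclidean ball is $B(x,r)$, with $B(r)=B(0,r)$. For a path $\omega$, $|\omega|$ is its number of vertices. The parameter $t$ is an integer, and other times are rounded. We write $W$ for Brownian motion with covariance $I/4$.

**Capacity.** For finite $K$ let $e_K(u)=\mathbf 1(u\in K)\mathbb P_u(\tau_K^+=\infty)$ and $\mathrm{Cap}\,K=\sum_ue_K(u)$. This is one eighth of the capacity in [HS]. Capacity is increasing and subadditive. With $G$ the Green function,
$$\mathbb P_x(\tau_K<\infty)=\sum_uG(x,u)e_K(u).\tag{2.1}$$
We have $G(x,y)\asymp(1+|x-y|)^{-2}$ and $\mathbb E_xG(X_s,y)\lesssim1/s$. Hence, for $r,s\ge1$,
$$\sum_{x\in B(r)}\mathbb P_x(\tau_K<\infty)\lesssim r^2\,\mathrm{Cap}\,K,\qquad \mathbb P_x(X[s,\infty)\cap K\ne\varnothing)\lesssim\frac{\mathrm{Cap}\,K}s,\tag{2.2}$$
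$$\mathbb P_x(\tau_{B(r)^c}\le\tau_K<\infty)\lesssim r^{-2}\,\mathrm{Cap}\,K\qquad(|x|\le r/2).\tag{2.3}$$
For (2.3), apply (2.1) at the exit point from $B(r)$. The expected Green function from there to $u$ is $O(r^{-2})$: directly if $|u|\le3r/4$, and because it is at most $G(x,u)$ otherwise.

Let $\chi(K,K')=\mathrm{Cap}\,K+\mathrm{Cap}\,K'-\mathrm{Cap}(K\cup K')$. Since $e_{K\cup K'}\le e_K+e_{K'}$,
$$\chi(K,K')=\|e_K+e_{K'}-e_{K\cup K'}\|_1\le2\sum_ue_K(u)\mathbb P_u(\tau_{K'}<\infty)\le2\,\mathrm{Cap}\,K'.\tag{2.4}$$
For the first inequality, split the event that a walk from $x$ hits both sets according to which it hits first, divide by $G(0,x)$, and let $x\to\infty$. The sum in (2.4) is symmetric in $K,K'$ by (2.1), which gives the second inequality.

We recall from [ASS] (see also [HS, Lemma 2.5]) that
$$\mathbb E\,\mathrm{Cap}(X^t)\lesssim t/\log t.\tag{2.5}$$
The set $X[j,2j]-X_j$ is independent of $X_j$. So, by (2.1) and (2.5), $X'$ hits $X[j,2j]$ with probability $O(1/\log j)$, whatever the starting points. Summing dyadically,
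$$\mathbb P(X'[0,\infty)\cap X[s,s']\neq\varnothing)\lesssim\frac{1+\log(s'/s)}{\log s}\qquad(2\le s\le s').\tag{2.6}$$

**Loop-erasure.** For a finite or transient path $w$, let $k_0$ be the last visit to $w_0$ and $k_{i+1}$ the last visit to $w_{k_i+1}$. These are the **retained times**, and $\mathsf{LE}(w)_i=w_{k_i}$. Directly from the definition,
$$\mathsf{LE}(w)[i,j]=\mathsf{LE}(w[k_i,k_j]).\tag{2.7}$$
Put $\eta=\mathsf{LE}(X)$, and let $\eta\langle a,b\rangle$ be the subpath whose retained times lie in $[a,b]$. A time $k$ is a **cut time** if $X[0,k]\cap X(k,\infty)=\varnothing$. Loop-erasure splits at cut times. We use three known results.

**Lemma 2.1** ([Law, Lemma 7.7.4]; [HS, Lemma 3.5]). *If $3\le a\le b$ and $b-a\ge b/(\log b)^6$, then $[a,b]$ contains no cut time with probability $O(\log\log b/\log b)$.*

**Lemma 2.2** ([Law, Lemma 7.2.1]; [HS, Theorem 4.6]). *The joint law of the loop-erasure of $X^m$ and the numbers of visits to all vertices is the same whether loops are erased forwards or backwards.*

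**Theorem 2.3** ([LSW, Theorems 1.1 and 1.2]). *Let*
$$f_k'=\mathbb P(X'[1,k]\cap\eta=\varnothing\mid X),\qquad g_k'=\mathbb P(X'[0,k]\cap\eta=\{0\}\mid X).$$
*Then $(\log k)^{1/3}f'_k$ converges in every $L^p$, its mean tends to $\alpha$, and $\mathbb E[(f_k')^2g_k']\sim\pi^2/(12\log k)$.*

In [LSW] the time horizon is $k=n^2$ and the constant is $\pi^2/24$. General $k$ follows by monotonicity.

## 3 The length and capacity of loop-erased random walk

The goal of this section is the following uniform law of large numbers. Versions for a single interval are in [Law, Mar, Liu]. We include a short proof of the form we need.

**Proposition 3.1.** *Fix $L<\infty$. Let $\mathsf z(\omega)$ denote either $|\omega|/n_t$ or $\mathrm{Cap}(\omega)/\kappa_t$. Then*
$$\max_{0\le a\le b\le Lt}\Big|\mathsf z\big(\mathsf{LE}(X[a,b])\big)-\frac{b-a}t\Big|\to0$$
*in probability. The same holds with $\eta\langle a,b\rangle$ in place of $\mathsf{LE}(X[a,b])$.*

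We begin with the means.

**Lemma 3.2.** $\mathbb E|\eta\langle0,t\rangle|\sim n_t$ *and* $\mathbb E\,\mathrm{Cap}(\eta\langle0,t\rangle)\sim\kappa_t$.

*Proof.* For a simple path $\omega$ ending at $v$, let $f(\omega)=e_\omega(v)$ and $g(\omega)=\mathbb P_v(\tau_{\omega\setminus v}=\infty)$. A walk hits $\omega$ but not $\omega\setminus v$ exactly when it first hits $\omega$ at $v$ and then avoids $\omega\setminus v$. Sending its starting point to infinity gives
$$\mathrm{Cap}\,\omega-\mathrm{Cap}(\omega\setminus v)=f(\omega)g(\omega).$$
Let $L_k=\mathsf{LE}(X^k)$. Given $X^k$, the time $k$ is retained with probability $f(L_k)$. By Lemma 2.2, the two means are therefore $\sum_{k\le t}\mathbb Ef_k$ and $\sum_{k\le t}\mathbb E[f_k^2g_k]$, where
$$f_k=\mathbb P(X'[1,\infty)\cap L_k=\varnothing\mid X),\qquad g_k=\mathbb P(X'[0,\infty)\cap L_k=\{0\}\mid X).$$

We compare these with $f_k',g_k'$. Let $k_\pm=k(\log k)^{\pm10}$ and $B=B(\sqrt k(\log k)^{-3})$, and consider the events:

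1. $X[k,\infty)$ meets $B$, or $X'[0,k_-]$ leaves $B$;
2. $X[k,\infty)$ meets $X[0,k_-]$, or $X'[k_+,\infty)$ meets $X^k$;
3. $X'$ meets $X[k_-,k]$, or $X'[k_-,k_+]$ meets $X$.

The first two have probability $O((\log k)^{-6})$, by (2.2) and the Gaussian maximal inequality. The third has probability $O(\log\log k/\log k)$, by (2.6).

We always have $\eta\subseteq L_k\cup X[k,\infty)$, and off the second event $L_k\subseteq\eta\cup X[k_-,k]$. Off all three events it follows that $\{i:X_i'\in L_k\}=\{i\le k:X_i'\in\eta\}$. Hence
$$\mathbb E|f_k-f_k'|+\mathbb E|g_k-g_k'|=o((\log k)^{-1/3}).$$

Using only the first event, $f_k\le f'_{k_-}+\mathbb P(\text{event 1}\mid X)$. Decomposing at the last visit of $X'$ to $0$ gives $g_k\lesssim f_k$ and $g_k'\lesssim f'_{k/2}+1/k$. So all four variables have $L^4$ norm $O((\log k)^{-1/3})$, and the two differences have $L^3$ norm $o((\log k)^{-1/3})$. Theorem 2.3 now gives $\mathbb Ef_k\sim\alpha(\log k)^{-1/3}$ and $\mathbb E[f_k^2g_k]\sim\pi^2/(12\log k)$. ∎

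For the rest of the paper let $t_0=\lfloor t/\sqrt{\log t}\rfloor$. Note that
$$\kappa_t\ll t_0\ll n_t .$$
By Lemma 2.1, with probability $1-O_L(\log\log t/\sqrt{\log t})$ every interval of length $t_0$ in $[0,Lt]$ contains a cut time. On this event, for all $a\le b\le Lt$,
$$\mathsf{LE}(X[a,b])\text{ and }\eta\langle a,b\rangle\text{ differ only within }X[a,a+t_0]\cup X[b-t_0,b].\tag{3.1}$$

**Lemma 3.3.** *Let $M_t=\max_{0\le a\le b\le t}|\mathsf{LE}(X[a,b])|$. There is $C_0$ such that, for $Q=M_t/n_t$ and for $Q=\mathrm{Cap}(X^t)/\kappa_t$,*
$$\mathbb P(Q\ge C_0+x)\le t^{-x}\qquad(x\ge0).$$
*Moreover, for every $p\ge1$,*
$$\Big\|\sup_{0\le m\le\infty}|\mathsf{LE}(X^m)\cap B(\sqrt t)|\Big\|_p\lesssim_pn_t.\tag{3.2}$$

*Proof.* In both cases $\mathbb EQ\lesssim1$, by (2.5) or by (3.1) and Lemma 3.2. Both quantities are subadditive in the time interval; for $M_t$ this follows from (2.7).

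Split $[0,t]$ into about $(\log t)^3$ equal intervals. Then $Q\le\sum_iQ_i$, where the $Q_i$ are independent, $\sum_i\mathbb EQ_i\lesssim1$, and $Q_i\le1/\log t$ for large $t$. Thus
$$\mathbb E\,t^Q\le\prod_i(1+2\log t\;\mathbb EQ_i)\le t^{C_0},$$
and Markov's inequality gives the first claim.

For (3.2), let $\sigma_0=0$ and let $\sigma_{i+1}$ be the first visit to $B(\sqrt t)$ at or after time $\sigma_i+t$. Then $\mathbb P(\sigma_i<\infty)\le e^{-ci}$. Every visit to the ball lies in some interval $[\sigma_i,\sigma_i+t]$. By (2.7), each such interval contributes at most a fresh copy of $M_t$, simultaneously for all $m$. Minkowski's inequality completes the proof. ∎

*Proof of Proposition 3.1.* By (3.1) and Lemma 3.3, the quantities $\mathsf z(\mathsf{LE}(X[a,b]))$ and $\mathsf z(\eta\langle a,b\rangle)$ differ by $o(1)$, uniformly in $a,b$, with high probability. Both are bounded in $L^2$. By Lemma 3.2, $\mathbb E\,\mathsf z(\mathsf{LE}(X^{st}))\to s$ for each fixed $s>0$.

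Split $[0,st]$ into $N$ equal intervals $I_i$. Subadditivity gives
$$\mathsf z(\mathsf{LE}(X^{st}))\le\sum_{i=1}^N\mathsf z(\mathsf{LE}(X[I_i]))+o(1)$$
in probability. The summands are independent, with mean $s/N+o(1)$ and variance $O(s^2/N^2)$. Since $N$ is arbitrary, $\mathbb P(\mathsf z(\mathsf{LE}(X^{st}))>s+\varepsilon)\to0$ for each $\varepsilon>0$. Together with uniform integrability and convergence of the mean, this gives convergence in probability to $s$.

By translation invariance the claim holds for each fixed pair $(a/t,b/t)$. It holds uniformly because $\mathsf z(\eta\langle a,b\rangle)$ is monotone in the interval. ∎

**Corollary 3.4.** *Let $m=m_t$ be possibly random times with $m/t\to s$ in probability, and let $\gamma=\mathsf{LE}(X^m)$. Jointly with the convergence of $X_{\cdot t}/\sqrt t$ to $W$, we have $|\gamma|/n_t\to s$ and*
$$\frac1{\kappa_t}\sum_ie_\gamma(\gamma_i)\,\delta_{(\gamma_i/\sqrt t,\;i/n_t)}\Longrightarrow\int_0^s\delta_{(W_v,v)}\,dv .$$
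*This applies in particular to $\gamma=\eta[0,sn_t]$.*

*Proof.* Split $[0,m]$ into $N$ equal intervals, and let $\gamma^{(j)}$ be the part of $\gamma$ retained in the $j$th. By (2.7) and Proposition 3.1,
$$|\gamma^{(j)}|\le(s/N+o(1))n_t,\qquad e_\gamma(\gamma^{(j)})\le\mathrm{Cap}\,\gamma^{(j)}\le(s/N+o(1))\kappa_t .$$
The sums of the left sides over $j$ are $(s+o(1))n_t$ and $(s+o(1))\kappa_t$, so both bounds are asymptotic equalities. Let $N\to\infty$ and use the continuity of $W$. Finally, $\eta[0,j]=\mathsf{LE}(X^{k_j})$, and $k_{sn_t}/t\to s$ by Proposition 3.1. ∎

# Part II: The uniform spanning tree

## 4 Background

**Wilson's algorithm.** For $K\subseteq\mathbb Z^4$, let $\mathfrak F_K$ be the forest generated by Wilson's algorithm rooted at $K$ and at infinity [Wil, BLPS]. The **branch** of $x$ is its path to $K$ or to infinity, and has the law of $\mathsf{LE}(X^{\tau_K})$ under $\mathbb P_x$. Given that this branch is $\gamma$, the rest of the forest is $\mathfrak F_{K\cup\gamma}$.

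Let $\mathcal T(K)$ be the set of vertices whose branch ends in $K$, including $K$ itself. Thus $\mathfrak T_0=\mathcal T(\{0\})$. When $K$ is a path, we regard $\mathcal T(K)$ as a tree containing it. For $U\subseteq\mathbb Z^4$, let $\mathcal T^U(K)$ be the set of vertices whose branch in $\mathfrak F_{K\cup U^c}$ ends in $K\cap U$.

**Lemma 4.1.** *Fix $K$ and finitely many sets $D$. The forests $\mathfrak F_{K\cup D}$ can be coupled with $\mathfrak F_K$ so that every branch of $\mathfrak F_{K\cup D}$ ending in $K\setminus D$ is also a branch of $\mathfrak F_K$. If the sets $D$ are the complements of disjoint finite sets, then the forests $\mathfrak F_{K\cup D}$ are independent in this coupling.*

*Proof.* In a wired box, build all the forests by cycle popping [Wil] from the same stacks of arrows. Popping all cycles that avoid $K\cup D$ produces $\mathfrak F_{K\cup D}$, and uses only the stacks outside $D$. Continuing to pop produces $\mathfrak F_K$. A vertex whose arrows already lead to $K$ without meeting $D$ lies on no later cycle. Both conclusions pass to a subsequential weak limit as the box grows. ∎

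**Marking a vertex.** Let $K$ be finite, and let $\omega$ be a simple path from $u\in K\cap U$ to $x$. Time reversal and Lemma 2.2 show that the branch of $x$ in $\mathfrak F_{K\cup U^c}$ is the reversal of $\omega$ with probability
$$\sum_{m\ge0}\mathbb P_u\big(\tau_K^+>m,\ X^m\subseteq U,\ \mathsf{LE}(X^m)=\omega\big).\tag{4.1}$$
When $K=\{0\}$ and $U=\mathbb Z^4$, decomposing at the last visit to $0$ shows that this equals $\beta\sum_m\mathbb P(\mathsf{LE}(X^m)=\omega)$.

We will view $T$ from a marked vertex $x$, translated to the origin, so that the root $o$ moves to $-x$. Define a measure $\hat{\mathbb P}_t$ on rooted trees by
$$\hat{\mathbb E}_tH=\frac{Z_t}{V_t}\,\mathbb E\sum_{x\in T}H(T-x,-x).$$
Start Wilson's algorithm at $x$, and in the case of $\mathfrak T_0$ use Lemma 2.2 once more. This gives
$$\hat{\mathbb E}_tH=\frac1t\sum_{m\ge0}\mathbb E\,H\big(\mathcal T(\mathsf{LE}(X^m)),X_m\big)\quad(T=\mathfrak T_0),\qquad \hat{\mathbb E}_tH=\frac1{n_t}\sum_{j\ge0}\mathbb E\,H\big(\mathfrak P(\eta_j),\eta_j\big)\quad(T=\mathfrak P).\tag{4.2}$$
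Here $\mathfrak P(\eta_j)$ consists of $\eta[0,j]$ and the branches of $\mathfrak F_\eta$ that end on it.

Let $N_R$ be $t^{-1}\#\{m:X_m\in B(R\sqrt t)\}$ in the first case, and $n_t^{-1}\#\{j:\eta_j\in B(R\sqrt t)\}$ in the second. By (3.2) and the standard second moment bound on occupation times,
$$\|N_R\|_2\lesssim_R1.\tag{4.3}$$

**Super-Brownian motion.** We refer to [LG] for the following facts. Under $\mathbb P_z$, with $z=(y,h)$, let $W$ start at $y$, and put
$$\xi_s=(W_s,h+s),\qquad\mu_s=\int_0^s\delta_{\xi_v}\,dv .$$
Let $\mathbb N_z$ be the canonical measure started from $z$. For a finite measure $\nu$, let $\mathbb Q_\nu$ be the law of the sum of a Poisson process of occupation measures with intensity $\int\nu(dz)\mathbb N_z$. A superscript $U$ means that particles are killed on leaving the open set $U\subseteq\mathbb R^4$. The Palm formula states that
$$\mathbb N_z^U[\langle\mathbf Y,\phi\rangle F(\mathbf Y)]=\int_0^\infty\mathbb E_z\big[\mathbf 1(W[0,s]\subset U)\,\phi(\xi_s)\,\mathbb Q^U_{\mu_s}[F]\big]\,ds.\tag{4.4}$$
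By the Mecke formula, $\mathbb Q^U_\nu[\langle\mathbf Y,\phi\rangle^k]=\mathcal L^k1(\nu)$, where
$$\mathcal Lf(\nu)=\int\nu(dz)\int_0^\infty\mathbb E_z\big[\mathbf 1(W[0,s]\subset U)\,\phi(\xi_s)f(\nu+\mu_s)\big]\,ds .$$
For bounded $U$ and $\phi$, the exit time of $U$ has an exponential tail. The moments are then at most $C^kk!$, and so determine the law.

Under $\mathbb N$, the set $\mathbf R$ is compact and contains the origin. Its height $\mathbf h$, its spatial $\ell^1$ radius $\mathbf r$ and the total mass $|\mathbf Y|$ satisfy
$$\mathbb N(\mathbf h\ge a)=\frac2a,\qquad\mathbb N(|\mathbf Y|\ge a)=\sqrt{\frac2{\pi a}},\qquad\mathbb N(\mathbf r\ge a)=\frac\theta{a^2}.\tag{4.5}$$
The equation defining $\theta$ is $\frac18\Delta u=\frac12u^2$.

## 5 Convergence of the mass

A **test function** is a bounded continuous $\phi\ge0$ on $\mathbb R^4\times\mathbb R_+$ whose support is bounded in the spatial coordinate. Let $\mathcal M$ be the space of measures with the topology generated by the test functions. In this section we prove the following.

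**Proposition 5.1.** *For every test function $\phi$ and every bounded continuous $F:\mathcal M\to\mathbb R$,*
$$Z_t\,\mathbb E[\langle Y_t,\phi\rangle F(Y_t)]\to\mathbb N[\langle\mathbf Y,\phi\rangle F(\mathbf Y)].$$

We deduce it from a statement about the forest grown from a given set. Let $K$ be finite and carry a height function $h\ge0$. Extend $h$ along branches, increasing by one at each step away from $K$. Write $\iota(x)=(x/\sqrt t,h(x)/n_t)$ and
$$\nu_t[K]=\kappa_t^{-1}\sum_ue_K(u)\delta_{\iota(u)} .$$
A sequence $K=K_t$, with $t\to\infty$, is **admissible with limit $\nu$** if $|K_t|=O(t)$ and $\nu_t[K_t]$ converges weakly to the finite measure $\nu$.

**Proposition 5.2.** *Let $K_t$ be admissible with limit $\nu$. Let $U$ be an open ball or $\mathbb R^4$, and put $U_t=\sqrt t\,U\cap\mathbb Z^4$. Then*
$$Y^U_t:=V_t^{-1}\sum_{x\in\mathcal T^{U_t}(K_t)}\delta_{\iota(x)}$$
*converges in law in $\mathcal M$ to $\mathbb Q^U_\nu$.*

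The next lemma describes the effect of adding one branch. Put $c_m=\sum_{u\in K}\mathbb P_u(\tau_K^+>m)$. This decreases to $\mathrm{Cap}\,K$, and by time reversal it equals $\sum_x\mathbb P_x(\tau_K=m)$.

**Lemma 5.3.** *Let $K=K_t$ be admissible with limit $\nu$.*

*(i) $\sum_{m\le t_0}c_m=o(V_t)$ and $c_{t_0}=\mathrm{Cap}\,K+o(\kappa_t)$.*

*(ii) Let $s>0$, $m=\lfloor st\rfloor$ and $\gamma=\mathsf{LE}(X^m)$. Under the finite measure $\kappa_t^{-1}\sum_{u\in K}\mathbb P_u(\,\cdot\,;\tau_K^+>m)$, the rescaled path $X^m$, the point $\iota(X_m)$ and the measure $\nu_t[K\cup\gamma]$ converge jointly to $W[0,s]$, $\xi_s$ and $\nu+\mu_s$ under $\int\nu(dz)\mathbb P_z$.*

*Proof.* Let $H=\sum_{m\le t_0}c_m=\sum_x\mathbb P_x(\tau_K\le t_0)$, which is finite. A walk with $\tau_K\le t_0$ either makes its last visit to $K$ by time $2t_0$, or visits $K$ at least $t_0$ steps after $\tau_K$. By the last exit decomposition and (2.2),
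$$H\le(2t_0+1)\,\mathrm{Cap}\,K+CH\,\mathrm{Cap}(K)/t_0 .$$
Since $\mathrm{Cap}\,K\lesssim\kappa_t\ll t_0$, we get $H\lesssim t_0\kappa_t=o(V_t)$, and hence $c_{t_0/2}\lesssim\kappa_t$. The Markov property at time $t_0/2$ and (2.2) give
$$c_{t_0}-\mathrm{Cap}\,K=\sum_{u\in K}\mathbb P_u(t_0<\tau_K^+<\infty)\lesssim c_{t_0/2}\,\mathrm{Cap}(K)/t_0=o(\kappa_t).$$
This proves (i).

By (i), the measure in (ii) is within $o(1)$ in total variation of
$$\mathbf P=\kappa_t^{-1}\sum_{u\in K}\mathbb P_u(\,\cdot\,;\tau_K^+>t_0).$$
Under $\mathbf P$ the law of $\iota(X_0)$ tends to $\nu$, and the increments after time $t_0$ form an independent simple random walk.

The $\mathbf P$-measure of any event depending only on the increments is at most $|K|/\kappa_t=O(\log t)$ times its ordinary probability. By Lemma 3.3 and the Gaussian maximal inequality, outside $\mathbf P$-measure $o(1)$ the set $X^{3t_0}$ has capacity $O(t_0/\log t)=o(\kappa_t)$ and diameter $o(\sqrt t)$. It also has $o(n_t)$ vertices.

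By (2.2), $X[2t_0,\infty)$ then avoids $X^{t_0}$ outside measure $o(1)$. Lemma 2.1, applied to $X[t_0,\infty)$, now provides a cut time of $X$ in $[2t_0,3t_0]$. So $\gamma$ and $\mathsf{LE}(X[t_0,m])$ differ only within $X^{3t_0}$. By (2.4), their equilibrium measures differ by $o(\kappa_t)$ in $\ell^1$. Corollary 3.4 therefore gives the joint convergence of the path, of $\iota(X_m)$, and of $\nu_t[\gamma]$ to $\mu_s$.

It remains to show that $\chi(K,\gamma)=o(\kappa_t)$ in measure. By (2.4),
$$\chi(K,\gamma)\le2\,\mathrm{Cap}(X^{3t_0})+2\sum_ue_K(u)\,\mathbb P_u\big(X'\text{ hits }X[3t_0,m]\mid X\big).$$
By (2.6), the conditional mean of the sum given $X^{t_0}$ is $O(\kappa_t\log\log t/\log t)$. ∎

*Proof of Proposition 5.2.* It suffices to prove convergence in law of $\langle Y_t^U,\phi\rangle$ for each test function $\phi$. First let $U$ be a ball. For a function $f$ of sets with heights, define
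$$\mathcal L_tf(K)=\frac1{V_t}\sum_{x\in U_t}\mathbb E_x\big[\mathbf 1(\tau_K<\tau_{U_t^c})\,\phi(\iota(x))\,f\big(K\cup\mathsf{LE}(X^{\tau_K})\big)\big].$$
Wilson's algorithm gives $\mathbb E\langle Y_t^U,\phi\rangle^k=\mathcal L_t^k1(K_t)$.

*Moment bounds.* Let $S(K)=1+\mathrm{Cap}(K)/\kappa_t+|K|/t$. We claim that
$$\mathcal L_t(S^j)\lesssim_jS^{j+1}\qquad(j\ge0),\tag{5.1}$$
with constants depending also on $U$ and $\phi$. We have $\mathbb P_y(\tau_{U_t^c}>it)\lesssim e^{-ci}$. The Markov property at time $it$, the symmetry of the killed heat kernel and (2.2) give
$$\sum_x\mathbb P_x(it\le\tau_K<\tau_{U_t^c})\le\sum_{y\in U_t}\mathbb P_y(\tau_{U_t^c}>it)\,\mathbb P_y(\tau_K<\infty)\lesssim e^{-ci}\,t\,\mathrm{Cap}\,K.\tag{5.2}$$
On the event $\tau_K<\tau_{U_t^c}$, adding the new branch increases $S$ by at most $C(1+\tau_K/t)+\Xi$, where
$$\Xi=\sum_{i\ge0}\mathbf 1(\tau_{U_t^c}>it)\Big(\frac{\mathrm{Cap}(X[it,(i+1)t])}{\kappa_t}-C_0\Big)^+ .$$
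Lemma 3.3 gives $\|\Xi\|_j\lesssim_j1/\log t$ for $j\ge1$. Since $|U_t|/V_t\lesssim\log t$, it follows that $V_t^{-1}\sum_{x\in U_t}\mathbb E_x\Xi^j\lesssim_j1$. Together with (5.2), this proves (5.1). In particular $\mathcal L_t^k1\lesssim_kS^k$.

*Convergence of moments.* We show by induction on $k$ that $\mathcal L_t^k1(K_t)\to\mathcal L^k1(\nu)$ for every admissible sequence. Let $f_t=\mathcal L_t^{k-1}1$. By (5.1),
$$\mathcal L_t(f_t-f_t\wedge A)(K_t)\le A^{-1}\mathcal L_t(f_t^2)(K_t)=O(1/A).$$
By (4.1), with $\gamma=\mathsf{LE}(X^m)$,
$$\mathcal L_t(f_t\wedge A)(K)=\frac1t\sum_{m\ge0}\frac1{\kappa_t}\sum_{u\in K}\mathbb E_u\big[\mathbf 1(\tau_K^+>m,\,X^m\subseteq U_t)\,\phi(\iota(X_m))\,(f_t\wedge A)(K\cup\gamma)\big].$$
The terms with $m\ge Lt$ contribute $O(Ae^{-cL})$, by (5.2). By Lemma 5.3(i), the terms with $m\le t_0$ contribute $o(1)$, and the remaining summands in $m$ are bounded.

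For $m=\lfloor st\rfloor$, apply Lemma 5.3(ii) and Skorokhod's representation. The sets $K_t\cup\gamma$ are then almost surely admissible with limit $\nu+\mu_s$, so the induction hypothesis applies to them. The indicator of staying in the ball is almost surely continuous at $W[0,s]$. Dominated convergence, followed by $L\to\infty$ and $A\to\infty$, completes the induction. The limiting moments determine the law, so the proposition holds for balls.

*The whole space.* Let $\phi$ have spatial support in the ball of radius $R$, and let $U$ be the centred ball of radius $R'\ge2R$. In the coupling of Lemma 4.1, estimate (2.3) gives
$$\mathbb E\big|\langle Y_t^{\mathbb R^4},\phi\rangle-\langle Y_t^U,\phi\rangle\big|\lesssim\frac1{V_t}\sum_{x\in B(R\sqrt t)}\mathbb P_x(\tau_{U_t^c}\le\tau_K<\infty)\lesssim\frac{R^4}{R'^2}.$$
Since $\mathbb Q_\nu^U\to\mathbb Q_\nu$ as $R'\to\infty$, the proof is complete. ∎

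*Proof of Proposition 5.1.* Express the left side by (4.2). Only indices for which the root lies in a fixed ball $B(R\sqrt t)$ contribute.

Consider the indices $m\ge Lt$, or $j\ge Ln_t$. By (2.2) and Proposition 3.1, the probability that any of them puts the root in this ball is $O(R^2/L)+o(1)$. By (4.3) and Cauchy–Schwarz, their contribution is negligible as $L\to\infty$. By bounded convergence, it therefore suffices to identify the limit of the term $m=st$, or $j=sn_t$, for fixed $s>0$.

Let $A$ be the path from the marked vertex to the root. Translate the root back to the origin, and let $h$ be the distance to the root along $A$. By Corollary 3.4 and the time-reversal invariance of Brownian motion, the label of the marked vertex and $\nu_t[A]$ converge jointly to $(\xi_s,\mu_s)$. If $T=\mathfrak T_0$, the tree is $\mathcal T(A)$. Proposition 5.2, applied conditionally on $A$ through Skorokhod's representation, gives the limit $\mathbb E[\phi(\xi_s)\mathbb Q_{\mu_s}[F]]$. This is the integrand in (4.4).

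If $T=\mathfrak P$, we must compare $\mathfrak P(\eta_j)$ with $\mathcal T(A)$, where $A=\eta[0,j]$. By Lemma 4.1 we may take the former to be a subtree of the latter. Given $\eta$, the expected number of additional vertices in $B(R_1\sqrt t)$ is
$$\sum_{x\in B(R_1\sqrt t)}\mathbb P_x(\tau_D<\tau_A<\infty),\qquad D=\eta(j,\infty).$$
Split $D$ into $D'=\eta(j,L'n_t]$ and the remainder $D''$. By (2.1), the probability of hitting both $A$ and $D'$ is
$$\sum_uG(x,u)(e_A+e_{D'}-e_{A\cup D'})(u).$$
Its sum over $x$ is $O(R_1^2t\,\chi(A,D'))$, which is $o(V_t)$ in probability by Proposition 3.1.

Given $R'\ge2R_1$, the set $D''$ avoids $B(R'\sqrt t)$ with high probability when $L'$ is large. By (2.3), it then contributes $O(R_1^4R'^{-2}V_t)$. Letting $R'\to\infty$ shows that the two trees have the same limit in $\mathcal M$. ∎

## 6 A lower mass bound

Let $\Gamma(x,y)$ be the path between $x$ and $y$ in $T$. Define a metric on $T$, and the volumes of its balls, by
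$$\mathsf d_t(x,y)=\max\Big\{\frac{\operatorname{diam}\Gamma(x,y)}{\sqrt t},\frac{d(x,y)}{n_t}\Big\},\qquad b(x,\varepsilon)=\#\{y\in T:\mathsf d_t(x,y)\le\varepsilon\},$$
where the diameter is Euclidean.

**Proposition 6.1.** *For all $R,\lambda\ge1$ and $t\ge3$,*
$$Z_t\,\mathbb P\big(\exists\,x\in T\cap B(R\sqrt t):\ \mathsf d_t(0,x)>2/\lambda,\ \ b(x,2/\lambda)<\lambda^{-10}V_t\big)\lesssim_R\lambda^{-1}.$$

This will follow from an estimate around a single vertex.

**Lemma 6.2.** *Let $p\ge1$, $1\le\lambda\le t^{1/5}$ and $r=\sqrt t/(4\lambda)$. There is an event $\mathscr B$, determined by $X$, with $\mathbb P(\mathscr B)\lesssim_p\lambda^{-p}$, off which the following hold for every $0\le m\le\infty$, with $K=\mathsf{LE}(X^m)$.*

*(i) $|K\cap B(r)|\le n_t/(2\lambda)$.*

*(ii) Suppose that $K\not\subseteq B(r)$, and let $\omega$ be the part of $K$ before it first leaves $B(r)$. Given $X$, with probability $1-O_p(\lambda^{-p})$, at least $\lambda^{-10}V_t$ vertices have a branch in $\mathfrak F_K$ that stays in $B(r)$, ends in $\omega$, and has length at most $n_t/(2\lambda)$.*

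*Proof of Proposition 6.1 given Lemma 6.2.* Use the representation (4.2), with $K=\mathsf{LE}(X^m)$ or $K=\eta$. Suppose that $\mathscr B$ does not occur and that $\mathsf d_t(0,o)>1/\lambda$. By (i), the path from $0$ to the root $o$ must leave $B(r)$, so it contains $\omega$. The vertices counted in (ii) therefore belong to the tree, and lie within $\mathsf d_t$-distance $1/\lambda$ of $0$. Take $p=22$ and use (4.3). For $1\le\lambda\le t^{1/5}$ we obtain
$$\hat{\mathbb P}_t\big(o\in B(R\sqrt t),\ \mathsf d_t(0,o)>1/\lambda,\ b(0,1/\lambda)<\lambda^{-10}V_t\big)\le\mathbb E\big[N_R(\mathbf 1_{\mathscr B}+C\lambda^{-22})\big]\lesssim_R\lambda^{-11}.\tag{6.1}$$

Now let $x$ be as in the proposition, and put $\lambda_j=2^j\lambda$. Since $b\ge1$, there is a largest $j\ge0$ with $b(x,2/\lambda_j)<\lambda_j^{-10}V_t$. It satisfies $\lambda_j\le V_t^{1/10}\le t^{1/5}$.

By maximality, at least $(2\lambda_j)^{-10}V_t$ vertices $y$ have $\mathsf d_t(x,y)\le1/\lambda_j$. By the triangle inequality, each of them satisfies
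$$y\in B((R+1)\sqrt t),\qquad\mathsf d_t(0,y)>1/\lambda_j,\qquad b(y,1/\lambda_j)<\lambda_j^{-10}V_t .$$
Markov's inequality and (6.1) bound the left side of the proposition by $C_R\sum_j\lambda_j^{10}\lambda_j^{-11}\lesssim_R\lambda^{-1}$. ∎

To prove Lemma 6.2, we first show that a set of typical capacity collects mass inside a single ball.

**Lemma 6.3.** *For all $c,C,\varepsilon>0$ there is $\delta>0$ such that the following holds for all large integers $\rho$. Let $z\in\mathbb Z^4$, $U=B(z,\rho)$ and $K\subseteq U$. Suppose that*
$$|K|\le C\rho^2,\qquad\mathrm{Cap}\,K\le C\kappa_{\rho^2},\qquad\mathrm{Cap}(K\cap B(z,\rho/2))\ge c\kappa_{\rho^2}.$$
*Then, with probability at least $1-\varepsilon$, at least $\delta V_{\rho^2}$ vertices of $\mathcal T^U(K)$ have a branch of length at most $n_{\rho^2}$.*

*Proof.* Take $z=0$, $t=\rho^2$ and $h=0$ on $K$. If the lemma fails, there are counterexamples with $\rho\to\infty$ and $\delta\to0$. A subsequence of them is admissible, with some limit $\nu$.

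Let $K_1=K\cap B(\rho/2)$ and $K_2=K\setminus B(3\rho/4)$. By (2.4), $\chi(K_1,K_2)\lesssim\kappa_t^2/t=o(\kappa_t)$. Hence
$$e_K(B(3\rho/4))\ge\mathrm{Cap}\,K-\mathrm{Cap}\,K_2\ge\mathrm{Cap}\,K_1-\chi(K_1,K_2)\ge(c-o(1))\kappa_t .$$
So $\nu$ charges the interior of the unit ball. The canonical measure has infinite total mass, so the limit in Proposition 5.2 almost surely charges the open set $\mathbb R^4\times[0,1)$. The portmanteau theorem gives a contradiction. ∎

*Proof of Lemma 6.2.* We may assume that $\lambda$ is large in terms of $p$. All the radii used below are then large, and their logarithms are comparable to $\log t$. Part (i) follows from (3.2) and Markov's inequality, since $n_{r^2}\lesssim\lambda^{-2}n_t$. We prove (ii) in four steps.

*Step 1: dividing the walk into legs.* Let $\rho_j=4^j\lambda^{-2}\sqrt t$, and let $J$ be the largest integer with $\rho_J\le r$. Thus $J\asymp\log\lambda$. For $j\ge0$ put
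$$\partial_j=\{x:\rho_j\le|x|<\rho_j+1\},\qquad\mathcal A_j=\{x:\tfrac32\rho_j<|x|<3\rho_j\},$$
and let $\mathcal A_{-1}=\varnothing$.

Starting at its first visit to $\partial_0$, cut $X$ each time it reaches a sphere $\partial_j$ different from the last one visited. Call the pieces **legs**. The **level** of a leg is the index of the sphere on which it starts. The annulus $\mathcal A_j$ is visited only by legs of levels $j$ and $j+1$.

From one leg to the next the level changes by one. It increases with conditional probability at least $3/4$, since a walk from $\partial_j$ ever reaches $\partial_{j-1}$ with probability close to $1/16$. By Azuma's inequality we may choose an integer $A=A(p)$ such that, with probability at least $1-\lambda^{-p}$,
$$\text{every leg after the first }AJ\text{ has level greater than }J.\tag{6.2}$$
Put $k=20A$.

*Step 2: most legs are good.* Let $\varepsilon,L,\delta,c>0$ be constants, to be chosen in this order. For a leg $E$ of level $l$, let $E^+$ be its closed $\delta\rho_l$-neighbourhood. Call $E$ **good** if the following hold.

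(a) It lasts at most $L\rho_l^2$ steps, and $\mathrm{Cap}\,E\le L\kappa_{\rho_l^2}$.

(b) $\mathrm{Cap}\,E^+\le\varepsilon\rho_l^2$.

(c) For all times $a<b$ in the leg with $|X_a-X_b|\ge\delta\rho_l/20$, we have $\mathrm{Cap}(\mathsf{LE}(X[a,b]))\ge c\kappa_{\rho_l^2}$.

(d) It avoids $\tilde E^+\cap(\mathcal A_{l-1}\cup\mathcal A_l)$ for every earlier leg $\tilde E$ that has level $l-1$, $l$ or $l+1$, satisfies (b), and is among the first $k$ legs of its level.

We bound the probability that each condition fails, given the earlier legs.

The leg stays in $B(5\rho_l)$. By the exit time estimate and (2.5), condition (a) holds with probability at least $1-\varepsilon$ when $L$ is large.

The ratio $\mathrm{Cap}(E^+)/\rho_l^2$ is comparable to the probability that an independent walk, started at distance $20\rho_l$ from the start of $E$, hits $E^+$. Independent Brownian motions in $\mathbb R^4$ started at distinct points almost surely do not intersect. So, by Donsker's theorem, transience and Markov's inequality, the probability that (a) holds and (b) fails is at most $\varepsilon$ when $\delta$ is small.

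For small $c$, Donsker's theorem shows that with probability at least $1-\varepsilon$ any displacement of $\delta\rho_l/20$ within the first $L\rho_l^2$ steps takes time at least $2c\rho_l^2$. By Proposition 3.1, the probability that (a) holds and (c) fails is then at most $2\varepsilon$.

Finally, the set to be avoided in (d) has capacity at most $48k\varepsilon\rho_l^2$. Its distance from the start of the leg is at least $\rho_l/4$. By (2.1), it is hit with probability $O(k\varepsilon)$.

Thus each leg is bad with conditional probability at most $Ck\varepsilon$. The probability that at least $J/20$ of the first $AJ$ legs are bad is at most $2^{AJ}(Ck\varepsilon)^{J/20}$. Choose $\varepsilon=\varepsilon(p)$ so that this is at most $\lambda^{-p}$. Let $\mathscr B$ be the union of this event, the failure of (6.2), and the failure of (i).

Call $j\in\{0,\dots,J-3\}$ **clean** if levels $j$ and $j+1$ each have at most $k$ legs, all of them good. Off $\mathscr B$, at most $J/20$ of the levels up to $J$ have more than $k$ legs, and at most $J/20$ contain a bad leg. So at least $J/2$ indices are clean.

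*Step 3: a ball in each clean annulus.* Work off $\mathscr B$, and let $K,\omega$ be as in (ii). For each clean $j$, choose $z\in\omega$ with $2\rho_j\le|z|<2\rho_j+1$. Put
$$\rho=\lfloor\delta\rho_j/2\rfloor,\qquad U_j=B(z,\rho)\subseteq\mathcal A_j .$$
By (d), only one leg $E$ visits $U_j$. Hence the retained time of every vertex of $K\cap U_j$ lies in the time interval of $E$.

The leg $E$ stays in $B(r)$. The first vertex of $K$ outside $B(r)$ comes after $z$, so its retained time comes after the end of $E$. It follows that
$$K\cap U_j\subseteq\omega .$$

Follow $K$ from $z$ until just before it leaves $B(z,\rho/2)$. By (2.7), this subpath is $\mathsf{LE}(X[a,b])$ for two times $a<b$ in $E$, and $|X_a-X_b|\ge\delta\rho_j/5$. The level of $E$ is $j$ or $j+1$, so (c) applies. Together with (a), this shows that $K\cap U_j$ satisfies the hypotheses of Lemma 6.3, with constants depending only on $p$.

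*Step 4: independent trials.* The balls $U_j$ are disjoint. Given $X$, Lemma 4.1 makes the forests $\mathfrak F_{K\cup U_j^c}$ independent, and their branches ending in $K\cap U_j$ are branches of $\mathfrak F_K$.

Apply Lemma 6.3 with a failure probability $\varepsilon'=\varepsilon'(p)$ so small that $(\varepsilon')^{J/2}\le\lambda^{-p}$. With conditional probability at least $1-\lambda^{-p}$, some ball then contains $c_pV_{\rho^2}$ vertices whose branches stay in it, end in $\omega$, and have length at most $n_{\rho^2}$. Since $\lambda^{-2}\sqrt t\lesssim_p\rho\le r$,
$$c_pV_{\rho^2}\gtrsim_p\lambda^{-8}V_t,\qquad n_{\rho^2}\lesssim\lambda^{-2}n_t .$$
For large $\lambda$, this proves (ii). ∎

## 7 The scaling limit and the tails

*Proof of Theorem 1.4.* Suppose that $T\not\subseteq B(\sqrt t)$, so that $T$ contains a vertex $x$ with $\sqrt t\le|x|<\sqrt t+1$. Then either the event of Proposition 6.1 occurs with $R=2$ and $\lambda=3$, or $T$ has at least $3^{-10}V_t$ vertices in $B(3\sqrt t)$. By that proposition, (4.2), (4.3) and Markov's inequality,
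$$Z_t\,\mathbb P(T\not\subseteq B(\sqrt t))=O(1).$$
Since $Z_{R^2t}/Z_t\to R^2$, it follows that $\limsup_tZ_t\,\mathbb P(T\not\subseteq B(R\sqrt t))\lesssim R^{-2}$.

Let $\mathscr G(R,\lambda)$ be the event that $T\subseteq B(R\sqrt t)$ and the event of Proposition 6.1 does not occur. We have shown that
$$\lim_{R\to\infty}\limsup_{\lambda\to\infty}\limsup_{t\to\infty}Z_t\,\mathbb P(\mathscr G(R,\lambda)^c)=0.\tag{7.1}$$
On $\mathscr G(R,\lambda)$, every $z\in\mathcal R_t$ satisfies
$$|z|\le3/\lambda\qquad\text{or}\qquad Y_t(\{z':|z'-z|\le3/\lambda\})\ge\lambda^{-10}.\tag{7.2}$$

Fix a nonzero test function $\phi$, and consider the finite measures $Z_t\langle Y_t,\phi\rangle\,d\mathbb P$. Under them, Proposition 5.1 says that $Y_t$ converges in $\mathcal M$ to $\mathbf Y$ under $\langle\mathbf Y,\phi\rangle\,d\mathbb N$. In particular $\langle Y_t,\phi\rangle$ is tight, so (7.1) also holds with these measures in place of $Z_t\mathbb P$. The spatial confinement in $\mathscr G$ then upgrades convergence in $\mathcal M$ to weak convergence.

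Take a Skorokhod representation. Every point of $\mathbf R$ is approximated by points of $\mathcal R_t$. Conversely, the $Y_t$-mass at distance at least $1/\lambda$ from $\mathbf R$ tends to zero. By (7.2), on $\mathscr G(R,\lambda)$ and for large $t$, the set $\mathcal R_t$ lies within $4/\lambda$ of $\mathbf R$. Hence $(Y_t,\mathcal R_t)$ converges jointly to $(\mathbf Y,\mathbf R)$ under the weighted measures.

It remains to remove the weight. Take $\phi$ equal to $1$ on $\{|y|\le R\}\times\mathbb R_+$. Let $\psi:\mathbb R_+\to[0,1]$ be continuous, vanish near $0$, and equal $1$ on $[\lambda^{-10},\infty)$. Since $\psi(v)/v$ is bounded and continuous,
$$Z_t\,\mathbb E[\Phi(Y_t,\mathcal R_t)\psi(\langle Y_t,\phi\rangle)]\to\mathbb N[\Phi(\mathbf Y,\mathbf R)\psi(\langle\mathbf Y,\phi\rangle)].$$
If $3/\lambda<\varepsilon$, then by (7.2) the factor $\psi$ equals $1$ on $\mathscr G(R,\lambda)\cap\{\Phi\ne0\}$. Moreover $\mathbb N(\Phi\neq0)<\infty$, and $\langle\mathbf Y,\phi\rangle>0$ almost everywhere. Letting $\lambda\to\infty$ and then $R\to\infty$, the theorem follows from (7.1). ∎

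*Proof of Theorems 1.1 and 1.3.* The tails in (4.5) are continuous in $a$, so Theorem 1.4 gives
$$Z_t\,\mathbb P(\mathrm{rad}_{\rm int}(T)\ge n_t)\to2,\qquad Z_t\,\mathbb P(\mathrm{rad}_{\rm ext}(T)\ge\sqrt t)\to\theta.$$
For the volume, Theorem 1.4 handles the part of the event $\{|T|\ge V_t\}$ on which $\mathrm{rad}_{\rm ext}(T)\ge\varepsilon\sqrt t$. The remaining part has $Z_t\mathbb P$-measure $O(\varepsilon^2)+o(1)$, by Markov's inequality, Proposition 5.1 with $F=1$, and (4.4). Letting $\varepsilon\to0$ gives
$$Z_t\,\mathbb P(|T|\ge V_t)\to\sqrt{2/\pi}.$$

Now
$$\frac1{Z_t}=\frac{12\alpha(\log t)^{2/3}}{\pi^2t}\quad\text{for }\mathfrak P,\qquad\frac1{Z_t}=\frac{12\beta\log t}{\pi^2t}\quad\text{for }\mathfrak T_0 .$$
The equations $n_t=n$, $\sqrt t=n$ and $V_t=n$ have the asymptotic solutions
$$t\sim\alpha^{-1}n(\log n)^{1/3},\qquad t=n^2,\qquad t\sim\pi^{-1}\sqrt{6n\log n}.$$
Substituting these, and using monotonicity of the tails to round $t$, gives the six formulas. ∎

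*Proof of Corollary 1.2.* A vertex whose past has intrinsic radius $n+1$ has a child whose past has intrinsic radius $n$. Every vertex has exactly one parent. By the mass-transport principle, $\mathbb P(\mathrm{rad}_{\rm int}(\mathfrak P)=n)$ is therefore nonincreasing in $n$. The claim follows from Theorem 1.1 and the monotone density theorem. ∎

*Proof of Corollary 1.5.* We use two known facts [JR, BHJ]; see also [Hut, Section 9]. First,
$$\mathbb P(\mathrm{rad}_{\rm ext}(\mathrm{AvC})\ge r)\lesssim\mathbb P(\mathrm{rad}_{\rm ext}(\mathfrak T_0)\ge r).$$
Second, the expected number of topplings at $x$ is $O(G(0,x))$. The first fact and Theorem 1.3 give the bound on the radius. Markov's inequality then gives
$$\mathbb P(|\mathrm{Av}|\ge n)\lesssim\frac{\log r}{r^2}+\frac{r^2}n,$$
and we take $r=\lceil(n\log n)^{1/4}\rceil$. ∎
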